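# Zero-curvature geodesics on closed surfaces are closed

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a closed connected surface with a $C^{10}$ Riemannian metric that is not flat. We prove that every complete geodesic along which the curvature vanishes is closed, and that these geodesics have bounded length. No sign condition on the curvature is needed. For smooth nonpositively curved surfaces this answers questions of Katok and Burns: the singular set of the geodesic flow consists of finitely many closed orbits and flat cylinders. We then determine the closure of the set of ergodic measures on such surfaces, which answers two questions of Mella in dimension two.

## 1. Introduction

Let $M$ be a closed connected Riemannian surface with Gaussian curvature $K$, unit tangent bundle $\pi:SM\to M$ and geodesic flow $g^t$. Put
$$\Lambda=\{v\in SM: K(\pi g^tv)=0\text{ for all }t\in\mathbb R\}.$$
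This set is compact and invariant. The corresponding geodesics are called *flat*.

When $K\le0$, $\Lambda$ is the singular set. It is the obstruction to uniform hyperbolicity, and the main difficulty in the ergodic theory of the flow. The basic question about it is the following.

**Problem.** On a smooth closed surface of genus at least two with $K\le0$, is every flat geodesic closed, and do only finitely many free homotopy classes occur?

The problem is attributed to A. Katok in [RRW] and is Conjecture 1.2 in [W]. Its first half is also a question of Burns [BM].

### Previous results

- Cao and Xavier [CX] proved that flat strips of positive width consist of closed geodesics.
- Ruggiero's theorem on ideal triangles [R] implies that, for smooth metrics, a non-closed flat geodesic cannot be asymptotic to a closed one. Qiu [Q] showed that this can happen for a $C^{3,1/3}$ metric.
- Wu [W] solved the problem when $\{K<0\}$ has finitely many components. Wu, Liu and Wang [WLW] extended this to surfaces without focal points.
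- In October 2026, F. Rodriguez Hertz, J. Rodriguez Hertz and Wu [RRW] proved that $\Lambda$ has zero Liouville measure for $C^{3+\mathrm{Lip}}$ metrics with $K\le0$ on surfaces of negative Euler characteristic. This settled the ergodicity problem for these surfaces; see also [L, LL].

The authors of [RRW] record Katok's question as a stronger problem that remains open at higher regularity. They also announce work with Pesin showing that, for smooth metrics, invariant measures on $\Lambda$ have zero-dimensional angular conditionals. That work is also to treat surfaces without focal points.

### New results

We solve the problem, with no assumption on the genus or on the sign of $K$.

**Theorem A.** *Let $M$ be a closed connected surface with a $C^{10}$ Riemannian metric, and suppose that $K\not\equiv0$. Then every flat geodesic is closed, and the least periods of the flat geodesics are bounded. In particular, the prime flat geodesics lie in finitely many free homotopy classes. Moreover, $\Lambda$ is contained in finitely many $C^1$ surfaces in $SM$.*

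Flat tori show that the hypothesis $K\not\equiv0$ is needed. Qiu's example shows that some regularity is needed. We do not claim that $C^{10}$ is optimal.

**Corollary B.** *Let $M$ be a closed oriented $C^\infty$ surface of genus at least two without focal points, for instance with $K\le0$. Then $\Lambda$ is a finite union of closed orbits and of families of parallel closed orbits filling immersed flat cylinders. The geodesic flow is ergodic for Liouville measure.*

For $K\le0$, the last sentence is the theorem of [RRW]. Our proof does not use it.

Now let $M$ be as in Corollary B, with $K\le0$. Following [CS2, M], let $\Omega_{NF}$ be the set of vectors whose geodesics do not bound a flat strip. Let $\mathcal C$ be the weak-$*$ closure of the set of invariant probability measures carried by single periodic orbits in $\Omega_{NF}$.

Coudène and Schapira [CS1, CS2] showed that ergodic measures are dense exactly when there is no flat strip. Mella [M] introduced a set $\mathcal R_w\supset\Omega_{NF}$ of *weakly regular* vectors, recalled in Section 6. He asked for a description of $\mathcal C$, and whether every ergodic measure in $\mathcal C$ is carried by $\mathcal R_w$.

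By Corollary B, the complement of $\Omega_{NF}$ is a finite disjoint union of annuli
$$\mathcal B_i\cong(\mathbb R/\ell_i\mathbb Z)\times[0,w_i],\qquad w_i>0,$$
one for each maximal flat cylinder and each direction of travel. Let $\mathcal B_i^\circ$ be the annulus without its two boundary orbits, and let $\lambda_i$ be its normalized area measure.

**Theorem C.** *In this setting:*

1. *An invariant probability measure belongs to $\mathcal C$ if and only if its restriction to each $\mathcal B_i^\circ$ is a multiple, possibly zero, of $\lambda_i$.*
2. *The closure of the set of ergodic measures is the union of $\mathcal C$ and the set of periodic orbit measures in the $\mathcal B_i^\circ$.*
3. *An ergodic measure $\mu$ belongs to $\mathcal C$ if and only if $\mu(\mathcal R_w)=1$.*

### Idea of the proof of Theorem A

Curvature vanishes to high order along any flat geodesic on which other flat geodesics accumulate. Nearby geodesics therefore behave like Euclidean lines for a very long time. We use this twice.

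First, suppose a flat geodesic returns quickly, nearly parallel to itself, without closing up. It then keeps returning and drifts sideways. It sweeps out an almost flat strip wider than the surface, which is impossible. This is a quantitative relative of the strip-widening argument of [CX]. It shows that, for an aperiodic invariant measure $\mu$ on $\Lambda$, nearly parallel pairs of vectors are very rare.

Second, $\mu\times\mu$ is invariant under flowing either vector. For a pair that is not nearly parallel, these two flows generate all translations of the relative position. So the pair correlation of $\pi_*\mu$ is constant to high order at small distances, and this forces $\pi_*\mu$ to be a multiple of area. Hence $K\equiv0$.

The Euclidean model for the second step is Davidson's second-order analysis of line processes without parallel lines [D]. The aim of showing that a projected density has zero gradient also appears in [RRW], where it is reached by Fourier analysis of the indicator function of $\Lambda$. Here $\mu$ is not assumed to have a density.

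## 2. Coordinates and vanishing of curvature

In Sections 2–4 the metric is $C^{10}$, $K\not\equiv0$, and $M$ is oriented. For Theorem A, orientability is arranged by passing to a double cover. The letter $C$ denotes constants that may change from line to line. We use the Sasaki distance on $SM$.

Let $R_\alpha$ be rotation by $\alpha$ in the fibres of $SM$, and put
$$h^y=R_{-\pi/2}\,g^y\,R_{\pi/2},\qquad \Psi_v(y,\alpha)=R_\alpha h^yv .$$
Thus $h^y$ moves a vector sideways by parallel transport. The flows $g,h,R$ are $C^9$, and their generators form a frame. So there is $\varepsilon_0>0$ such that the *flow boxes*
$$(\sigma,y,\alpha)\mapsto g^\sigma\Psi_v(y,\alpha),\qquad |\sigma|,|y|,|\alpha|<\varepsilon_0,$$
are uniformly bi-Lipschitz charts, each containing a ball of fixed radius about $v$.

The *Fermi map* of $v$ is $F_v(t,y)=\pi h^yg^tv$. After decreasing $\varepsilon_0$, it is a local diffeomorphism on $\mathbb R\times(-\varepsilon_0,\varepsilon_0)$ and an embedding on $(-\varepsilon_0,\varepsilon_0)^2$. The metric pulls back to $J^2dt^2+dy^2$, where $J=J_v$ satisfies
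$$J_{yy}=-k_vJ,\qquad J(t,0)=1,\qquad J_y(t,0)=0,\qquad k_v=K\circ F_v. \tag{2.1}$$
We may assume $\frac12\le J\le2$. The functions $k_v,J,J_y$ are jointly $C^8$ in $(v,t,y)$, and depend on $(v,t)$ only through $g^tv$.

The unit vector at $(t,y)$ making angle $\alpha$ with $\partial_t$ corresponds to $\Psi_{g^tv}(y,\alpha)$. Under parallel transport along any curve, this angle changes according to
$$d\alpha=J_y\,dt. \tag{2.2}$$
Consequently the geodesic vector field is
$$\frac{\cos\alpha}{J}\,\partial_t+\sin\alpha\,\partial_y+\frac{J_y\cos\alpha}{J}\,\partial_\alpha . \tag{2.3}$$
A geodesic close to that of $v$ can be parametrized by $t$. Writing $s$ for its arclength, with $s(0)=0$, we have
$$y'=J\tan\alpha,\qquad \alpha'=J_y,\qquad s'=J/\cos\alpha, \tag{2.4}$$
and
$$g^{s(t)}\Psi_v(y(0),\alpha(0))=\Psi_{g^tv}(y(t),\alpha(t)). \tag{2.5}$$

Let $\Lambda_*\subset\Lambda$ be the set of vectors along whose geodesics all derivatives of $K$ of order at most $8$ vanish. It is compact and invariant.

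**Lemma 2.1.** *Suppose that $v_n\to v$, that $(y_n,\alpha_n)\ne(0,0)$ tends to $(0,0)$, and that $v_n$ and $\Psi_{v_n}(y_n,\alpha_n)$ belong to $\Lambda$. Then $v\in\Lambda_*$.*

*Proof.* Write both vectors in the flow box of $v$. For large $n$ they cannot both lie on its central orbit segment, because the flow box of $v_n$ is injective. Hence there are nonzero $z_n\to0$ in $\mathbb R^2$ with $\Psi_v(z_n)\in\Lambda$.

Let $(\hat y_n(t),\hat\alpha_n(t))$ solve (2.4) with initial value $z_n$. These solutions tend to zero uniformly on compact intervals, and $k_v(t,\hat y_n(t))=0$.

Suppose $v\notin\Lambda_*$. Then there is a least $j\le8$ such that $\partial_y^jk_v(\cdot,0)\not\equiv0$. Choose a rectangle $I\times[-\eta,\eta]$ on which $\partial_y^jk_v$ does not vanish. By Taylor's formula, $k_v$ vanishes in this rectangle only where $y=0$.

So $\hat y_n\equiv0$ on $I$ for large $n$. Then (2.4) gives $\hat\alpha_n\equiv0$ on $I$, and uniqueness of solutions gives $z_n=0$. This is a contradiction. ∎

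**Lemma 2.2.** *The following estimates are uniform in $v$ and $t$.*

*(a) If $v\in\Lambda_*$, then as $y\to0$,*
$$J_y=o(|y|^9),\qquad J-1=o(|y|^{10}),\qquad J_t=O(|y|^9).$$

*(b) If $v\in\Lambda$ and $\Psi_{g^tv}(y,\alpha)\in\Lambda$, then as $(y,\alpha)\to0$,*
$$J_y(t,y)=o(|y|^3),\qquad J(t,y)-1=o(|y|^4).$$

*Proof.* (a) Taylor's formula and compactness of $\Lambda_*$ give $k_v=o(|y|^8)$ and $\partial_tk_v=O(|y|^7)$ uniformly. Integrating (2.1) gives the first two estimates. The third follows from the equation $(J_t)_{yy}=-k_vJ_t-(\partial_tk_v)J$, whose initial data are zero.

(b) By invariance of $\Lambda$ we may take $t=0$. It suffices to consider sequences $v_n\to v$ and $(y_n,\alpha_n)\to0$ with $y_n\neq0$. By Lemma 2.1, $v\in\Lambda_*$. Therefore
$$\sup_{|y|\le|y_n|}|\partial_y^2k_{v_n}(0,y)|\to0 .$$
The function $k_{v_n}(0,\cdot)$ vanishes at both $0$ and $y_n$, so it is $o(y_n^2)$ between these points. Now integrate (2.1). ∎

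## 3. Flat geodesics return slowly

**Proposition 3.1.** *Let $A\in\{2,5\}$. Let $v_n\in\Lambda$, and if $A=5$ assume $v_n\in\Lambda_*$. Suppose that*
$$g^{P_n}v_n=\Psi_{v_n}(y_n,\alpha_n),\qquad 0<\delta_n:=\max\{|y_n|,|\alpha_n|^{1/A}\}\to0,$$
*where $P_n\in\mathbb R$. Then $|P_n|\,\delta_n^{A-2}\to\infty$.*

*Proof.* Suppose not. Along a subsequence there is a constant $B$ such that
$$|P_n|\le B\delta_n^{2-A},\qquad (y_n/\delta_n,\ \alpha_n/\delta_n^A)\to(a,b),\qquad \max\{|a|,|b|\}=1 .$$
We write $v,P,\delta$ for $v_n,P_n,\delta_n$, and put
$$T=\delta^{1-A},\qquad L=2\operatorname{diam}M+2 .$$
Constants in this proof are independent of $n$.

*Step 1: the displacement evolves linearly.* Let $(y(t),\alpha(t),s(t))$ solve (2.4) with initial value $(y_n,\alpha_n,0)$. By (2.5),
$$g^{P+s(t)}v=\Psi_{g^tv}(y(t),\alpha(t)). \tag{3.1}$$
In particular, this vector belongs to $\Lambda$.

Put $u(\tau)=y(T\tau)/\delta$ and $\beta(\tau)=\alpha(T\tau)/\delta^A$. As long as $(u,\beta)$ stays in a fixed bounded set, Lemma 2.2 gives
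$$J_y=o(\delta^{2A-1}),\qquad J-1=o(\delta^{2A})$$
along the solution. Here we use part (b) if $A=2$ and part (a) if $A=5$. Hence
$$\frac{du}{d\tau}=\delta^{-A}J\tan\alpha=\beta+o(1),\qquad \frac{d\beta}{d\tau}=\delta^{1-2A}J_y=o(1),\qquad \frac{ds}{dt}=1+O(\delta^{2A}).$$
By the usual continuation argument, the solution exists on any given compact $\tau$-interval once $n$ is large. Uniformly on that interval,
$$(u(\tau),\beta(\tau))\to(a+b\tau,\ b),\qquad s(T\tau)-T\tau\to0 . \tag{3.2}$$

*Step 2: successive returns.* Put $D=3L(B+1)$. Choose $\tau_0$ so that $|a+b\tau|\ge1$ on $I=[\tau_0-D,\tau_0+D]$. This is possible because either $b\ne0$ or $|a|=1$.

Let $m=\lceil 2L/\delta\rceil\le3L/\delta$, and define
$$t_0=T\tau_0,\qquad t_{j+1}=P+s(t_j)\quad(0\le j<m).$$
If $t_j/T\in I$ and $n$ is large, then
$$|t_{j+1}-t_j|\le|P|+1\le(B+1)\delta T,$$
since $\delta T=\delta^{2-A}\ge1$. By induction, all the $t_j$ are defined and $t_j/T\in I$.

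Put $w_j=g^{t_j}v\in\Lambda$. Equation (3.1) says that
$$w_{j+1}=R_{\alpha(t_j)}h^{y(t_j)}w_j . \tag{3.3}$$
By (3.2), the numbers $y(t_j)$ all have the same sign, and
$$\delta/2\le|y(t_j)|\le C\delta,\qquad |\alpha(t_j)|\le C\delta^A .$$
So the sums $Y_j=\sum_{i<j}y(t_i)$ are monotone, have steps of size $O(\delta)$, and satisfy $L\le|Y_m|\le C$.

The maps $h^y$ with $|y|\le C$ are uniformly Lipschitz. Thus (3.3) gives
$$d(w_j,h^{Y_j}w_0)\le\sum_{i<j}d\big(h^{Y_j-Y_{i+1}}w_{i+1},\,h^{Y_j-Y_i}w_i\big)\le Cm\delta^A\le C\delta^{A-1}\to0 .$$
Pass to a subsequence along which $w_0$ converges to a vector $w$ and the sign of the $y(t_j)$ is constant. Since $\Lambda$ is closed, $h^yw\in\Lambda$ for all $y$ in an interval $I'$ of length $L$.

*Step 3: the surface is flat.* Consider the map
$$E:\mathbb R\times I'\to M,\qquad E(t,y)=\pi g^th^yw .$$
Its image lies in $\{K=0\}$. For fixed $y$, the field $\partial_yE$ is a Jacobi field along a flat geodesic. Its initial value is a unit normal vector and its initial derivative is zero. It is therefore a unit normal field for all $t$, and $E$ is a local isometry from the Euclidean strip.

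The interior of the strip contains a closed disc of radius $\operatorname{diam}M$. The map $E$ sends its radii to geodesic segments issuing from one point in every direction. These segments cover $M$. Hence $K\equiv0$, a contradiction. ∎

The case $A=2$ controls $\Lambda$ near its periodic orbits. For smooth surfaces of higher genus without focal points, the openness of the periodic part of $\Lambda$ was proved in [WLW].

**Corollary 3.2.** *Suppose $v\in\Lambda$ has period $P>0$, and $v_n\in\Lambda$ tends to $v$. Then for large $n$ the vector $v_n$ is periodic, with a period $P_n\to P$.*

*Proof.* We have $d(g^Pv_n,v_n)\to0$. The flow box of $v_n$ gives $g^{P_n}v_n=\Psi_{v_n}(y_n,\alpha_n)$ with $P_n\to P$ and $(y_n,\alpha_n)\to0$. By Proposition 3.1 with $A=2$, only finitely many $(y_n,\alpha_n)$ are nonzero. ∎

The case $A=5$ bounds the mass of thin boxes. For $v\in\Lambda_*$, $\theta\in\mathbb R/2\pi\mathbb Z$ and small $r>0$, put
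$$Q_r(v,\theta)=\{\Psi_{g^tv}(y,\alpha):\ |t|,|y|\le2r,\ |\alpha-\theta|\le r^5\}.$$

**Corollary 3.3.** *Let $\mu$ be an invariant probability measure carried by the non-periodic vectors of $\Lambda_*$. Then*
$$\sup_{v\in\Lambda_*,\ \theta}\mu(Q_r(v,\theta))=o(r^4)\qquad\text{as }r\to0. \tag{3.4}$$

*Proof.* Let $w,w'\in Q=Q_r(v,\theta)$. Since $d(w,w')\le Cr$, we can write
$$w'=g^\sigma R_\alpha h^yw,\qquad |\sigma|,|y|,|\alpha|\le Cr .$$
Both $h^y$ and $g^\sigma$ act by parallel transport along paths of length $O(r)$. These paths stay within $O(r)$ of the origin in the Fermi chart of $v$. By (2.2) and Lemma 2.2(a), they change the angle coordinate of that chart by $O(r^{10})$. The angle coordinates of $w$ and $w'$ differ by at most $2r^5$. Hence $|\alpha|\le Cr^5$.

Now suppose that $w\in\Lambda_*$ is not periodic and that $w'=g^Pw$. Then $g^{P-\sigma}w=\Psi_w(y,\alpha)$. If $(y,\alpha)=0$, then $P=\sigma$. Otherwise
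$$0<\max\{|y|,|\alpha|^{1/5}\}\le Cr .$$
Fix $B>0$. Proposition 3.1 with $A=5$ shows that for all sufficiently small $r$, uniformly in $v,\theta,w$,
$$|P|\le Cr\qquad\text{or}\qquad |P|>Br^{-3}.$$
The constant $C$ does not depend on $B$.

So a non-periodic orbit in $\Lambda_*$ spends time at most $Cr$ in $Q$ during any interval of length $Br^{-3}$. Integrating against $\mu$ gives $\mu(Q)\le Cr^4/B$. Since $B$ is arbitrary, (3.4) follows. ∎

## 4. Pair correlation

**Proposition 4.1.** *No invariant probability measure on $\Lambda_*$ satisfies (3.4).*

Throughout this section, suppose that $\mu$ is such a measure, and put $\nu=\mu\times\mu$.

Let $\mathcal U\subset SM\times SM$ be the open set of pairs $(v,w)$ with
$$w=\Psi_{g^tv}(y,\alpha),\qquad x:=(t,y)\in(-\varepsilon_0,\varepsilon_0)^2,\qquad \alpha\in\mathbb R/2\pi\mathbb Z .$$
We use $(v,x,\alpha)$ as coordinates on $\mathcal U$. A function of $(x,\alpha)$ with compact support in $x$ is regarded as a function on $SM\times SM$, equal to zero outside $\mathcal U$.

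Let $X_1$ and $X_2$ generate the geodesic flow in the first and second factor. Replacing $v$ by $g^\sigma v$ replaces $t$ by $t-\sigma$ and leaves $y,\alpha$ unchanged. So on functions of $(x,\alpha)$ we have $X_1=-\partial_t$, while $X_2$ is given by (2.3) with $J=J_v$. Invariance of $\mu$ gives
$$\int X_1G\,d\nu=\int X_2G\,d\nu=0\qquad\text{for all }G\in C^1(SM\times SM). \tag{4.1}$$

**Lemma 4.2.** *Let $\phi\in C^\infty(\mathbb R^2)$ be supported in $[-2,2]^2$. For $i=1,2$,*
$$\int(\partial_i\phi)(x/r)\,d\nu=o(r^4).$$

*Proof.* For $i=1$ the integral is zero, by (4.1) applied to $X_1$ and $\phi(x/r)$.

For $i=2$, put
$$b(\alpha)=\frac{\sin\alpha}{\sin^2\alpha+r^{10}},\qquad W(\alpha)=\frac{r^{10}}{\sin^2\alpha+r^{10}},\qquad G=r\,\phi(x/r)\,b(\alpha).$$
Then $b\sin\alpha=1-W$, and both $|b|$ and $|b'|$ are at most $r^{-10}W$. By (2.3),
$$
\begin{aligned}
X_2G+X_1(G\cos\alpha)={}&(1-W)\,(\partial_2\phi)(x/r)\\
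&+\cos\alpha\,(J^{-1}-1)\,b\,(\partial_1\phi)(x/r)
+\cos\alpha\,\frac{rJ_y}{J}\,b'\,\phi(x/r).
\end{aligned}
$$
The left side has integral zero by (4.1). For $v\in\Lambda_*$ and $|y|\le2r$, Lemma 2.2(a) shows that $J^{-1}-1$ and $rJ_y$ are $O(r^{10})$. So the last two terms are bounded by $CW$, and
$$\Big|\int(\partial_2\phi)(x/r)\,d\nu\Big|\le C\int_{\{|t|,|y|\le2r\}}W(\alpha)\,d\nu .$$

Cover the circle by the arcs of radius $r^5$ centred at $jr^5$ and at $\pi+jr^5$, where $j\in\mathbb Z$ and $|j|r^5\le\pi/2$. On the arcs with index $j$ we have $W\le C/(1+j^2)$. Integrating first in $w$, we bound the right side by
$$C\sum_{j\in\mathbb Z}\frac1{1+j^2}\ \sup_{v\in\Lambda_*,\,\theta}\mu(Q_r(v,\theta))=o(r^4).\qquad∎$$

*Proof of Proposition 4.1.* Choose a nonnegative function $\chi(x)=q(|x|^2)$ on $\mathbb R^2$, with $q$ smooth, that is supported in the open unit disc and has integral $1$. For small $r$ and $p,z\in M$, put
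$$\chi_{r,p}(z)=r^{-2}q\big(d(p,z)^2/r^2\big),\qquad f_r(z)=\int\chi_{r,\pi v}(z)\,d\mu(v).$$
Then $f_r$ is $C^1$, and $\int_Mf_r\,d\mathrm{vol}\to1$ as $r\to0$. We will show that $\|\nabla f_r\|_{L^2}\to0$.

By Fubini's theorem,
$$\|\nabla f_r\|_{L^2}^2=\int N_r\,d\nu,\qquad N_r(v,w)=\int_M\langle\nabla\chi_{r,\pi v},\nabla\chi_{r,\pi w}\rangle\,d\mathrm{vol}.$$

Fix $v\in\Lambda_*$ and work in its Fermi chart. On the disc $|x|\le20r$, Lemma 2.2(a) shows that the metric coefficients are Euclidean up to $O(r^{10})$, and that the Christoffel symbols are $O(r^9)$. For $p,z$ in the disc $|x|\le3r$, the geodesic equation therefore gives
$$\exp_z^{-1}p=p-z+O(r^{11}).$$
It follows that
$$\nabla\chi_{r,p}(z)=-2r^{-4}q'\big(d(p,z)^2/r^2\big)\exp_z^{-1}p=r^{-3}(\nabla\chi)\Big(\frac{z-p}{r}\Big)+O(r^7).$$
The integral defining $N_r$ is over a region of area $O(r^2)$. Hence
$$N_r(v,w)=r^{-4}\Phi(x/r)+O(r^6), \tag{4.2}$$
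where $x$ is the position of $\pi w$ in the chart and
$$\Phi(\xi)=\int_{\mathbb R^2}\nabla\chi(\zeta)\cdot\nabla\chi(\zeta-\xi)\,d\zeta=-\Delta(\chi*\chi)(\xi).$$
If $\pi w$ lies outside the disc $|x|\le3r$, then $N_r(v,w)$ and $\Phi(x/r)$ both vanish. So (4.2) holds uniformly on $\Lambda_*\times SM$.

Now $\Phi=\partial_1\phi_1+\partial_2\phi_2$, where $\phi_i=-\partial_i(\chi*\chi)$ is supported in $[-2,2]^2$. Lemma 4.2 gives
$$\|\nabla f_r\|_{L^2}^2=r^{-4}\,o(r^4)+O(r^6)\to0 .$$
By the Poincaré inequality on the closed connected surface $M$, the functions $f_r$ converge in $L^2$ to the positive constant $1/\mathrm{vol}(M)$.

On the other hand, $f_r$ is supported within distance $r$ of $\{K=0\}$. Since $K\not\equiv0$, it vanishes on a fixed nonempty open set for all small $r$. This is a contradiction. ∎

## 5. Proofs of Theorem A and Corollary B

*Proof of Theorem A.* By Corollary 3.2, the non-periodic vectors of $\Lambda$ form a compact invariant set. Suppose that it is nonempty, and let $Z$ be a minimal subset.

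Every $v\in Z$ is recurrent and not periodic. So there are $P_n\to\infty$ with
$$g^{P_n}v=\Psi_v(y_n,\alpha_n),\qquad (0,0)\ne(y_n,\alpha_n)\to(0,0).$$
By Lemma 2.1, $Z\subset\Lambda_*$. Being compact and invariant, $Z$ carries an invariant probability measure. That measure satisfies (3.4) by Corollary 3.3, contradicting Proposition 4.1. Hence every vector in $\Lambda$ is periodic.

By Corollary 3.2, the least period is locally bounded on $\Lambda$. By compactness it is bounded. Loops of bounded length in a closed manifold represent only finitely many free homotopy classes.

Finally, let $v\in\Lambda$ have period $P$. The return map of the transversal $\Psi_v$ is the time-$P$ map $(y,\alpha)\mapsto(y(P),\alpha(P))$ of (2.4). By Corollary 3.2, all points of $\Lambda$ on this transversal that are close enough to $v$ are fixed by it.

The linearization of (2.4) at the zero solution is $y'=\alpha$, $\alpha'=0$. So the derivative of $y(P)-y(0)$ with respect to $\alpha(0)$ equals $P\ne0$ at the origin. By the implicit function theorem, the fixed points near the origin lie on a $C^1$ curve. Flowing this curve for a short time gives a $C^1$ surface containing a neighbourhood of $v$ in $\Lambda$. Finitely many such surfaces cover $\Lambda$. ∎

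*Proof of Corollary B.* By Gauss–Bonnet, $K\not\equiv0$. So Theorem A shows that $\Lambda$ consists of periodic orbits and has zero Liouville measure.

We use two known facts about smooth closed surfaces of genus at least two without focal points. The numbering is that of the arXiv version of [WLW].

- If $\Lambda$ consists of periodic orbits, then it is a finite union of isolated periodic orbits and of sets of vectors tangent to flat strips [WLW, Theorem 1.7].
- The flow is ergodic for the restriction of Liouville measure to $SM\setminus\Lambda$. This is Pesin's theorem [P] combined with [WLW, Theorem 1.4].

The corollary follows. ∎

## 6. Proof of Theorem C

Let $M=\widetilde M/\Gamma$ be a closed oriented $C^\infty$ surface of genus at least two with $K\le0$. We use the following standard facts.

- The space $\widetilde M$ is Gromov hyperbolic, and $\Gamma$ acts on its boundary circle as a cocompact Fuchsian group. In particular, two axes of elements of $\Gamma$ that share one endpoint share both.
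- The geodesics with a given pair of endpoints fill a flat strip of finite width, possibly zero.

By Corollary B there are finitely many maximal strips of positive width modulo $\Gamma$. The stabilizer of each is infinite cyclic and acts on it by translations. This gives the disjoint embedded annuli
$$\mathcal B_i=\{h^yg^tv_i:\ t\in\mathbb R/\ell_i\mathbb Z,\ 0\le y\le w_i\}.$$
In particular, $\Omega_{NF}=SM\setminus\bigcup_i\mathcal B_i$ is open.

A vector $v$ is *weakly regular* [M] if, for every $\varepsilon>0$, there are $\tau^+,\tau^-\ge0$ and $u^+,u^-\in\Omega_{NF}$ such that
$$d\big(g^{\pm t}u^\pm,\ g^{\pm(t+\tau^\pm)}v\big)<\varepsilon\qquad\text{for all }t\ge0 .$$
Building on [CS2], Mella proves the following [M, Proposition B]. If $\Omega_{NF}$ is open and contains at least three periodic orbits, then every invariant probability measure carried by $\mathcal R_w$ belongs to $\mathcal C$.

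Both hypotheses hold here. Since $\Omega_{NF}\subset\mathcal R_w$, the set $\mathcal C$ is the closure of the set of invariant probability measures carried by $\mathcal R_w$. In particular, $\mathcal C$ is convex.

For small $\eta>0$, the parameters
$$(t,y,\alpha)\in(\mathbb R/\ell_i\mathbb Z)\times(0,w_i)\times(-\eta,\eta)$$
are coordinates on an open set $U_i\supset\mathcal B_i^\circ$, through $R_\alpha h^yg^tv_i$. There the geodesic vector field is $\cos\alpha\,\partial_t+\sin\alpha\,\partial_y$.

**Step 1: $\mathcal R_w=SM\setminus\bigcup_i\mathcal B_i^\circ$.** A half-orbit that stays in $U_i$ must have $\alpha=0$. So no vector of $\mathcal B_i^\circ$ is weakly regular.

Let $v$ be a boundary vector of $\mathcal B_i$, lifted to $S\widetilde M$. Take a vector $u$ based near $\pi v$, just outside the maximal strip, with the same forward endpoint as $v$. By convexity of the distance between geodesics, its forward orbit stays close to that of $v$. Its geodesic shares exactly one endpoint with the strip, so it is not an axis. Hence $u$ projects to $\Omega_{NF}$. The same argument works in backward time, so $v\in\mathcal R_w$.

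Call an invariant probability measure *balanced* if its restriction to each $\mathcal B_i^\circ$ is a multiple of $\lambda_i$.

**Step 2: the balanced measures form a closed set.** Let $\mu$ be invariant, and let $\phi\in C_c^\infty(0,w_i)$ and $\zeta\in C_c^\infty(-\eta,\eta)$. Invariance, applied to $\phi(y)\zeta(\alpha)$, gives
$$\int_{U_i}\phi'(y)\,\zeta(\alpha)\sin\alpha\,d\mu=0 .$$
So the image of the signed measure $\phi'(y)\,\mu|_{U_i}$ under the coordinate $\alpha$ is concentrated at $0$. If $\zeta(0)=1$, it follows that
$$\int_{\mathcal B_i^\circ}\phi'(y)\,d\mu=\int_{U_i}\phi'(y)\zeta(\alpha)\,d\mu .$$
The right side is weak-$*$ continuous in $\mu$. The left side vanishes for all $i$ and $\phi$ exactly when $\mu$ is balanced. This proves the claim. In particular, every measure in $\mathcal C$ is balanced.

**Step 3: $\lambda_i\in\mathcal C$.** Let $S\subset\widetilde M$ be a corresponding maximal strip, of width $w=w_i$, and fix $o\in S$. Let $a\in\Gamma$ translate $S$ forward by $\ell=\ell_i$, with attracting and repelling endpoints $a^+$ and $a^-$.

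Choose $b\in\Gamma$ such that $b^{-1}a^-$ and $ba^+$ lie on opposite sides of $S$. A high power of an element whose axis crosses $S$ has this property. Put $c_n=a^nb$. North–south dynamics on the boundary circle gives
$$(c_n^-,c_n^+)\to(b^{-1}a^-,\ a^+),\qquad a^{-n}(c_n^-,c_n^+)\to(a^-,\ ba^+).$$

Let $\sigma_n$ be an axis of $c_n$. Along a subsequence, $\sigma_n$ and $a^{-n}\sigma_n$ converge to geodesics with these limiting endpoints. The two limits are disjoint from $S$, lie on opposite sides of it, and are not axes. Since $\Omega_{NF}$ is open, $\sigma_n$ projects to a periodic orbit in $\Omega_{NF}$ for large $n$.

Moreover, $\sigma_n$ contains points $p_n,q_n$ on opposite sides of $S$ with
$$d(p_n,o)\le R,\qquad d(q_n,a^no)\le R,$$
for a constant $R$. Thus $d(p_n,q_n)$ and the period $d(p_n,c_np_n)$ are both $n\ell+O(1)$.

Let $\tau_n$ be the length of $\sigma_n\cap S$. The distance to $S$ is convex along $\sigma_n$, and is at most $R$ between $p_n$ and $q_n$. Where $\sigma_n$ leaves $S$, in either direction, this distance has slope $w/\tau_n$. So for $\varepsilon>0$, the time spent at distance in $(0,\varepsilon]$ from $S$ is at most $2\varepsilon\tau_n/w$.

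The time spent at distance in $[\varepsilon,R]$ is bounded independently of $n$. Otherwise, translating by powers of $a$ and passing to a limit would give a geodesic parallel to $S$ and outside it, contradicting maximality. Therefore
$$\tau_n\le d(p_n,q_n)\le(1+2\varepsilon/w)\,\tau_n+C_\varepsilon .$$
Since $\varepsilon$ is arbitrary, $\tau_n/(n\ell)\to1$.

So, up to a fraction tending to zero, one period of the orbit consists of a single crossing of the cylinder. The crossing is made in the forward direction, at a constant angle tending to zero. The periodic orbit measures therefore converge to $\lambda_i$.

**Conclusion.** By Step 1, a balanced measure is a convex combination of the $\lambda_i$ and a measure carried by $\mathcal R_w$. By Step 3 and convexity, it belongs to $\mathcal C$. Together with Step 2, this proves (1).

An ergodic measure is either carried by $\mathcal R_w$, and then belongs to $\mathcal C$, or is a periodic orbit measure in some $\mathcal B_i^\circ$, and then is not balanced. This proves (3).

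The periodic orbit measures in the finitely many closed annuli $\mathcal B_i$ form a compact set, and those on the boundary orbits belong to $\mathcal C$. So the union described in (2) is closed. It contains every ergodic measure and consists of limits of ergodic measures. This proves (2). ∎

## References

[BM] K. Burns and V. S. Matveev, *Open problems and questions about geodesics*, Ergodic Theory Dynam. Systems 41 (2021); arXiv:1308.5417.

[CX] J. Cao and F. Xavier, *A closing lemma for flat strips in compact surfaces of non-positive curvature*, preprint, 2008.

[CS1] Y. Coudène and B. Schapira, *Counterexamples in nonpositive curvature*, Discrete Contin. Dyn. Syst. 30 (2011); arXiv:1004.5272.

[CS2] Y. Coudène and B. Schapira, *Generic measures for geodesic flows on nonpositively curved manifolds*, J. Éc. polytech. Math. 1 (2014); arXiv:1401.5282.

[D] R. Davidson, *Construction of line-processes: second-order properties*, in Stochastic Geometry (E. F. Harding and D. G. Kendall, eds.), Wiley, 1974.

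[L] T. Lefeuvre, *On the singular set of the geodesic flow on nonpositively curved surfaces*, arXiv:2610.16612.

[LL] F. Liu and X. Liu, *The ergodicity of geodesic flows on rank one manifolds of nonpositive curvature*, arXiv:2609.12381.

[M] P. Mella, *Genericity of ergodic measures on non-positively curved manifolds with flat strips*, arXiv:2509.04916.

[P] Ya. B. Pesin, *Geodesic flows on closed Riemannian manifolds without focal points*, Math. USSR-Izv. 11 (1977).

[Q] H. Qiu, *A flat geodesic with a periodic asymptote*, arXiv:2610.30707.

[R] R. O. Ruggiero, *Flatness of Gaussian curvature and area of ideal triangles*, Bol. Soc. Brasil. Mat. 28 (1997).

[RRW] F. Rodriguez Hertz, J. Rodriguez Hertz and W. Wu, *Ergodicity of the geodesic flow on nonpositively curved surfaces*, arXiv:2610.27697.

[W] W. Wu, *On the ergodicity of geodesic flows on surfaces of nonpositive curvature*, Ann. Fac. Sci. Toulouse Math. (6) 24 (2015), 625–639.

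[WLW] W. Wu, F. Liu and F. Wang, *On the ergodicity of geodesic flows on surfaces without focal points*, Ergodic Theory Dynam. Systems 43 (2023); arXiv:1812.04409.
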